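\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Global rigidity of two-dimensional skyrmions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chiral skyrmions are maps from the plane to the sphere which minimise the energy of a chiral magnet in degree $-1$. Since the work of Bogdanov and Yablonskii they have been described by an axisymmetric ansatz. We prove that the ansatz is exact: the axisymmetric skyrmion is the only minimiser, up to translation. This holds in the whole range of Melcher's existence theorem, in the whole ferromagnetic phase of the isotropic model, and, at zero field, whenever a minimiser exists. As a consequence we identify the saturation field of the isotropic model. We also prove that minimisers of unit degree in the baby Skyrme model exist and are hedgehogs.
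\end{abstract}

\maketitle

\section{Introduction}
We consider the energy of a planar \emph{chiral magnet} with magnetisation $m\colon\R^2\to\Sp$:
\begin{gather*}
\E(m)=\int_{\R^2}\frac12|\nabla m|^2+\kappa\,(m-e_3)\cdot(\nabla\times m)+V(m_3)\dd x,\\
V(m_3)=h(1-m_3)+A(1-m_3^2).
\end{gather*}
Here $\kappa>0$ is the strength of the \emph{Dzyaloshinskii--Moriya interaction}, $h\ge0$ is the applied field and $A\in\R$ is the anisotropy. We always assume that
\[
B:=h+2A>0 .
\]
The second term differs from the customary $\kappa\,m\cdot(\nabla\times m)$ by a divergence. Its interfacial version is obtained by rotating $(m_1,m_2)$ through a right angle, so our results cover that model too. The energy space and the \emph{degree} are
\[
\M=\{m\colon\R^2\to\Sp\;;\;m-e_3\in H^1(\R^2)\},\qquad
Q(m)=\frac1{4\pi}\int_{\R^2}\omega\dd x,
\]
where $\omega=m\cdot(\partial_1m\times\partial_2m)$.

\subsection*{Axisymmetric skyrmions}
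Bogdanov and Yablonskii \cite{BY} and Bogdanov and Hubert \cite{BH} described solitons of $\E$ in polar coordinates $(r,\vartheta)$ by the ansatz
\[
m_\theta=\bigl(-\sin\theta(r)\sin\vartheta,\ \sin\theta(r)\cos\vartheta,\ \cos\theta(r)\bigr),
\qquad \theta(0)=\pi,\quad\theta(\infty)=0 .
\]
Such a map has degree $-1$, and the Euler--Lagrange equation reduces to
\begin{equation}\label{eq:ode}
\theta''+\frac{\theta'}r-\frac{\sin\theta\cos\theta}{r^2}+\frac{2\kappa\sin^2\theta}r-(h+2A\cos\theta)\sin\theta=0 .
\end{equation}

\subsection*{The minimisation problem}
Melcher \cite{Mel} proved that $\E$ has a minimiser of degree $-1$ if $A=0$ and $h\ge\kappa^2$. Li and Melcher \cite{LM} proved that the axisymmetric skyrmion is a strict \emph{local} minimiser if $h$ is sufficiently large. These works leave open whether the global minimiser is axisymmetric and whether it is unique. Rearrangement does not apply directly, because the chiral term favours long level curves of $m_3$. Our first result answers both questions.

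\begin{theorem}\label{thm:main}
Assume one of the following:
\[
\text{(a) } h\ge\kappa^2;\qquad
\text{(b) } A=0,\ h\ge0.79\,\kappa^2;\qquad
\text{(c) } h=0,\ A>\tfrac{\pi^2}8\kappa^2 .
\]
Then \eqref{eq:ode} has a decreasing solution $\theta$ with $m_\theta\in\M$ and $Q(m_\theta)=-1$ such that
\begin{equation}\label{eq:main}
\E(m)\ge-Q(m)\,\E(m_\theta)\qquad\text{for all }m\in\M .
\end{equation}
Equality holds only for $m\equiv e_3$ and for the translates of $m_\theta$. In particular, these translates are the only minimisers of $\E$ in degree $-1$.
\end{theorem}

The next result shows that (c) is optimal, and that (b) contains every field at which the uniform state is a ground state.

\begin{theorem}\label{thm:threshold}
(i) Let $h=0$. Then $\E$ has a minimiser in degree $-1$ if and only if $A>\pi^2\kappa^2/8$.

(ii) Let $A=0$. There is exactly one $h_c>0.79\,\kappa^2$ at which $\E(m_\theta)=0$. We have $\E\ge0$ on all of $\M$ if and only if $h\ge h_c$.
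\end{theorem}

Numerically, $h_c\approx0.801\kappa^2$ \cite{BH}. Part (ii) shows that no configuration, of any shape or degree, beats the uniform state before the axisymmetric skyrmion does.

The strategy resembles Niebel's proof that bubbles with surface tension are circular \cite[Section 2]{Nie}. There, identities valid for every closed curve, such as the Gau\ss--Bonnet formula and the divergence theorem, are combined with a Pohozaev identity. The Cauchy--Schwarz and isoperimetric inequalities then give rigidity without any closeness to a circle. Here every level curve of $m_3$ is analogous to such a bubble. On each level we have a Gau\ss--Bonnet formula for the direction of $(m_1,m_2)$ and a divergence identity. Added with weights read off from a Pohozaev identity for \eqref{eq:ode}, they turn the energy into a constant plus a quadratic form. This form is positive definite exactly when
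\[
|\theta'|,\qquad \frac{\sin\theta}r,\qquad\sqrt{2V(\cos\theta)}
\]
are the sides of a non-degenerate triangle. The conformal mapping estimates of \cite{Nie} are not needed.

Section \ref{sec:id} contains this reduction. We verify the triangle inequalities in Section \ref{sec:profile} and prove the two theorems in Section \ref{sec:proof}.

\subsection*{Baby skyrmions}
The \emph{baby Skyrme model} replaces the chiral term by a quartic one:
\[
\F(m)=\int_{\R^2}\frac12|\nabla m|^2+\frac12\omega^2+V(m_3)\dd x .
\]
The standard choices are $A=0$ \cite{PSZ} and $h=0$ \cite{Wei}. Maps obtained from some $m_\theta$ by a translation and a rotation about $e_3$ are called \emph{hedgehogs}, and numerical work indicates that they are optimal in degree $-1$. In Section \ref{sec:baby} we apply the isoperimetric inequality on every level and confirm this.

\begin{theorem}\label{thm:baby}
For all $h\ge0$ and $B>0$, the functional $\F$ attains its minimum on $\{m\in\M\;;\;Q(m)=-1\}$, and every minimiser is a hedgehog. If $h\ge2A$, the function $\theta$ is the same for all minimisers.
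\end{theorem}

\subsection*{Literature}
On the line $B=0$, which we exclude, the chiral skyrmion is an explicit harmonic map, and its minimality follows from Bogomolny-type identities. See D\"oring and Melcher \cite{DM}, Barton-Singer, Ross and Schroers \cite{BRS}, and Ibrahim and Shimizu \cite{IS}, who found the threshold $h=\kappa^2$ on that line. Proposition \ref{prop:identity} can be viewed as a Bogomolny identity with variable weights. Null Lagrangians adapted to a given solution are a classical tool; compare \cite{Siv} in elasticity.

For $B>0$, the earlier results on the shape of skyrmions that we know of are perturbative or restricted to the ansatz. Besides \cite{LM}, Gustafson and Wang \cite{GW} analysed axisymmetric skyrmions for small $\kappa$. Komineas, Melcher and Venakides \cite{KMV} constructed zero-field solutions of \eqref{eq:ode} for small $\kappa$. Bernand-Mantel, Muratov and Simon \cite{BMS} showed, in a model that includes stray fields, that skyrmions approach harmonic maps at weak coupling.

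Existence results for baby skyrmions with the potential $(1-m_3)^2$ are due to Lin and Yang \cite{LY} and Li and Zhu \cite{LZ}. We know of no earlier proof of symmetry for the potentials in Theorem \ref{thm:baby}. The use of distribution functions in its proof follows the scalar theory of symmetrisation \cite{Tal,BZ}. This account may omit very recent preprints.

\section{Degree, divergence and Pohozaev identities: a conditional result}\label{sec:id}

We use the following functions of $\theta\in(0,\pi)$:
\begin{gather*}
s=\sin\theta,\qquad c=\cos\theta,\qquad k=\kappa(1-c),\qquad y=\cot^2(\theta/2),\qquad U=h+By,\\
f=\sqrt{2V(c)}=\sqrt{h(1-c)^2+Bs^2}=(1-c)\sqrt U .
\end{gather*}
A subscript $\theta$ denotes differentiation in $\theta$. For a function $\theta(r)$ we write
\[
\xi=-\theta',\qquad q=s/r .
\]
A \emph{profile} is a solution $\theta\in C^1([0,\infty))$ of \eqref{eq:ode} such that $\theta(0)=\pi$, $\xi>0$ on $[0,\infty)$, $\xi\ge q$, and $\theta,\theta'$ decay exponentially. This section proves the following criterion.

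\begin{proposition}\label{prop:cond}
Let $\theta$ be a profile such that
\begin{equation}\label{eq:triangle}
\xi-q<f<\xi+q\qquad\text{for all }r>0 .
\end{equation}
Then \eqref{eq:main} holds, with equality only for $e_3$ and the translates of $m_\theta$.
\end{proposition}

Let $m\in\M$ and $\varphi=\arccos m_3$. On $\Omega=\{0<\varphi<\pi\}$ we write
\[
m=(\sin\varphi\;n^\perp,\cos\varphi),\qquad n=(\cos\alpha,\sin\alpha),\qquad n^\perp=(-\sin\alpha,\cos\alpha).
\]
No global choice of $\alpha$ is needed, since we only use $n$ and $\nabla\alpha=(m_1\nabla m_2-m_2\nabla m_1)/\sin^2\varphi$. Set
\[
X=-\nabla\varphi,\qquad Y=\sin\varphi\,(\partial_2\alpha,-\partial_1\alpha).
\]
Outside $\Omega$ we have $\nabla m=0$ almost everywhere, and we put $X=Y=0$. In expressions involving $m$, functions of $\theta$ are evaluated at $\theta=\varphi(x)$. The chain rule gives
\begin{equation}\label{eq:XY}
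|\nabla m|^2=|X|^2+|Y|^2,\quad \omega=-X\cdot Y,\quad
\kappa(m-e_3)\cdot(\nabla\times m)=-k\,n\cdot(X+Y).
\end{equation}
For $m=m_\theta$ we have $n=x/|x|$, $X=\xi n$ and $Y=qn$.

The first identity says that the total turning of $n$ along the level curves of $\varphi$ is fixed by the degree.

\begin{lemma}\label{lem:degree}
For every bounded Borel function $\eta$ on $(0,\pi)$,
\[
\int_\Omega\eta\,X\cdot Y\dd x=-2\pi Q(m)\int_0^\pi\eta\,s\dd\theta .
\]
\end{lemma}

\begin{proof}
By stereographic projection of the domain, $m$ is a map in $H^1(\Sp;\Sp)$. For such maps $\int\chi(m)\,\omega\dd x=Q(m)\int_{\Sp}\chi$ for all continuous $\chi$. Indeed, this is classical for smooth maps, and these are dense \cite{SU}. Hence the claim holds for $\eta\in C([0,\pi])$. Both sides are finite signed measures acting on $\eta$, so it holds in general.
\end{proof}

\begin{lemma}\label{lem:div}
Let $g\in C^1((0,\pi))$ satisfy $|g_\theta|+|g|/s\le C\theta$. Then
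\[
\int_\Omega-g_\theta\,n\cdot X+\frac gs\,n\cdot Y\dd x=0 .
\]
\end{lemma}

\begin{proof}
The formula $G(m)=g(\varphi)n$, with $G(\pm e_3)=0$, defines a Lipschitz map $G\colon\Sp\to\R^2$ which is $C^1$ away from the poles. We have $|DG(m)|\le C|m-e_3|$ and $|G(m)|\le C|m-e_3|^2$. Thus $G\circ m\in W^{1,1}(\R^2)$, and its divergence has integral zero. This divergence vanishes almost everywhere outside $\Omega$. On $\Omega$ it equals the integrand, because $\nabla\cdot n=n\cdot Y/s$.
\end{proof}

\begin{proposition}\label{prop:identity}
Let $\xi,q,\tau\in C^1((0,\pi))$ with $|\tau|\le1$, and set $M=\xi-\tau q$ and $N=q-\tau\xi$. Assume that
\begin{equation}\label{eq:weights}
f^2=\xi^2+q^2-2\tau\xi q,\qquad (Ns)_\theta=2\kappa s^2-M .
\end{equation}
Then every $m\in\M$ satisfies
\begin{align*}
\E(m)={}&-2\pi Q(m)\int_0^\pi\tau s\dd\theta+2h\,|\{m=-e_3\}|\\
&+\frac12\int_\Omega|X-\xi n|^2+|Y-qn|^2-2\tau\,(X-\xi n)\cdot(Y-qn)\dd x .
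\end{align*}
\end{proposition}

\begin{proof}
By the first relation in \eqref{eq:weights}, one half of the last integrand equals
\[
\tfrac12\bigl(|X|^2+|Y|^2+f^2\bigr)-\tau X\cdot Y-M\,n\cdot X-N\,n\cdot Y .
\]
By \eqref{eq:XY}, the energy density on $\Omega$ is this expression plus
\[
\tau X\cdot Y+(M-k)\,n\cdot X+(N-k)\,n\cdot Y .
\]
Lemma \ref{lem:degree} evaluates the integral of the first term. For the other two, let $g=(N-k)s$. Since $(ks)_\theta=2\kappa s^2-k$, we have $g_\theta=k-M$. Moreover,
\[
f^2=M^2+(1-\tau^2)q^2=N^2+(1-\tau^2)\xi^2
\]
gives $|M|,|N|\le f\le C\theta$. Hence these two terms integrate to zero by Lemma \ref{lem:div}. The complement of $\Omega$ contributes $V(-1)\,|\{m=-e_3\}|$ to the energy.
\end{proof}

The weights come from two identities of Pohozaev type. Multiplying \eqref{eq:ode} by $r^2\theta'$ and by $r\theta'$, we find
\begin{gather}
H'=2r^2\xi s\,(2\kappa q-h-2Ac),\qquad\text{where } H:=r^2(\xi^2-q^2),\label{eq:H}\\
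\Bigl(\frac r2\,(q^2+f^2-\xi^2)\Bigr)'=\xi\,(M-2\kappa s^2),\qquad\text{where } M:=\frac{\xi^2+f^2-q^2}{2\xi}.\label{eq:poho}
\end{gather}

\begin{proof}[Proof of Proposition \ref{prop:cond}]
We regard $r,\xi,q$ as functions of $\theta\in(0,\pi)$ and set
\[
\tau=\frac{\xi^2+q^2-f^2}{2\xi q}.
\]
Then $|\tau|<1$ by \eqref{eq:triangle} and $\xi\ge q$. The function $\xi-\tau q$ is the function $M$ in \eqref{eq:poho}, and $Ns=\frac r2(q^2+f^2-\xi^2)$. Thus \eqref{eq:poho} gives \eqref{eq:weights}. Proposition \ref{prop:identity} applied to $m_\theta$ yields $\E(m_\theta)=2\pi\int_0^\pi\tau s\dd\theta$. Applied to $m$ it yields \eqref{eq:main}, by the Cauchy--Schwarz inequality.

If equality holds, then $X=\xi n$ and $Y=qn$ almost everywhere in $\Omega$. As $\xi$ and $q$ are bounded, $m$ is Lipschitz and $\Omega$ is open. If $\Omega$ is empty, then $m\equiv e_3$. Otherwise let $\Omega_0$ be a component of $\Omega$. There we have $\nabla\varphi=-\xi n$ and $\nabla\alpha=n^\perp/r(\varphi)$, so
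\[
\nabla\bigl(r(\varphi)n\bigr)=n\otimes n+n^\perp\otimes n^\perp=\mathrm{Id}.
\]
Hence $r(\varphi)n=x-x_0$ for some $x_0$, that is, $m=m_\theta(\cdot-x_0)$ on $\overline{\Omega_0}$. On $\partial\Omega_0$ we have $m=\pm e_3$, and $m_\theta$ takes such a value only at the origin. Therefore $\Omega_0=\R^2\setminus\{x_0\}$.
\end{proof}

\section{The axisymmetric profiles}\label{sec:profile}

\subsection{Existence}
We use a shooting argument. The hypothesis below says that a straight domain wall has positive energy.

\begin{lemma}\label{lem:exist}
If $\int_0^\pi f\dd\theta>\pi\kappa$, then a profile exists.
\end{lemma}

\begin{proof}
By the usual contraction argument at the regular singular point $r=0$, equation \eqref{eq:ode} has a unique solution $\theta_p$ with $\theta_p(0)=\pi$ and $\theta_p'(0)=-p$. It is global and depends continuously on $(p,\kappa,h,A)\in\R^4$ in $C^1_{\rm loc}([0,\infty))$. For $p>0$ let $(0,r_p)$ be the maximal interval on which $\theta_p>0$ and $\theta_p'<0$. Define
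\[
\mathcal O=\{p\;;\;r_p<\infty,\ \theta_p(r_p)=0\},\qquad
\mathcal T=\{p\;;\;H<0\text{ somewhere in }(0,r_p)\}.
\]
For $p\in\mathcal O$ we have $\theta_p'(r_p)<0$ by uniqueness. Hence both sets are open. On $(0,r_p)$,
\begin{equation}\label{eq:cot}
\Bigl(\log\frac{\cot(\theta/2)}r\Bigr)'=\frac{\xi-q}s,\qquad\lim_{r\to0}\frac{\cot(\theta/2)}r=\frac p2 .
\end{equation}

\emph{Any $p\notin\mathcal O\cup\mathcal T$ gives a profile.} In this case $\xi\ge q$, so $r_p=\infty$, and $\theta\to0$ by \eqref{eq:cot}. Then $\theta''+\theta'/r=(B+o(1))\theta$. Exponential decay of $\theta$ follows from the maximum principle, and that of $\theta'$ by integration.

\emph{The two sets are disjoint.} By \eqref{eq:H}, $H'$ has the sign of
\[
2\kappa\frac{\cot(\theta/2)}r-\frac B{1-c}+2A .
\]
By \eqref{eq:cot}, this expression decreases on any interval where $H<0$. A maximal such interval starts at a zero of $H$, so the expression is negative throughout it. Thus $H$, once negative, keeps decreasing up to $r_p$. But $H(r_p)>0$ for $p\in\mathcal O$.

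\emph{Small $p$ belong to $\mathcal T$.} If $p\notin\mathcal T$, then $\theta_p$ decreases from $\pi$ to $0$ on $(0,r_p)$, and integration of \eqref{eq:poho} gives $\int_0^\pi M\dd\theta\le\pi\kappa$. Also $M\ge\sqrt{(f^2-q^2)_+}$. As $p\to0$ we have $\theta_p\to\pi$ locally uniformly, so $q\to0$ at each fixed level $\theta\in(0,\pi)$. If arbitrarily small $p$ lay outside $\mathcal T$, Fatou's lemma would give $\int_0^\pi f\dd\theta\le\pi\kappa$.

\emph{Large $p$ belong to $\mathcal O$.} As $p\to\infty$, the functions $\theta_p(r/p)$ converge in $C^1_{\rm loc}$ to $2\operatorname{arccot}(r/2)$. So $\theta_p$ reaches $\pi/2$ at some $r_1\le3/p$, and $q\ge p/3$ on $(0,r_1]$. By \eqref{eq:H}, $H$ increases there and $H(r_1)\ge2\delta/p$, with $\delta>0$ independent of $p$. Consider $r\in(r_1,r_p)$ for as long as $H\ge\delta/p$. Then $rs\le4/p$ by \eqref{eq:cot}, and
\[
\log\frac r{r_1}\le\int_0^{\pi/2}\frac{\dd\theta}{\sqrt{s^2+\delta/p}}\le\frac12\log p+C .
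\]
Thus $r\le Cp^{-1/2}$, and \eqref{eq:H} gives $H\ge2\delta/p-Cp^{-3/2}$. For large $p$ the bound $H\ge\delta/p$ therefore persists up to $r_p$. Hence $r_p<\infty$ and $\theta_p'(r_p)\ne0$, which means $p\in\mathcal O$.

Since $(0,\infty)$ is connected, it is not the union of $\mathcal O$ and $\mathcal T$.
\end{proof}

\subsection{The triangle inequalities}
It suffices to check them at the origin.

\begin{lemma}\label{lem:triangle}
A profile with $p:=\xi(0)\ge\sqrt h$ satisfies \eqref{eq:triangle}.
\end{lemma}

\begin{proof}
We have to show that $u_\pm=q\pm(\xi-f)$ are positive. Equation \eqref{eq:ode} gives
\[
(\xi\pm q)'=-\frac{1\pm c}r(\xi\pm q)+\frac{2\kappa s^2}r-ff_\theta ,
\]
and therefore
\begin{equation}\label{eq:u}
u_\pm'=a_\pm u_\pm-\frac{s^2}r\,b_\pm,\qquad
a_\pm=f_\theta-\frac{1\pm c}r,\qquad
b_\pm=\frac{f_\theta}s\pm\Bigl(\frac f{1\mp c}-2\kappa\Bigr).
\end{equation}
Here
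\[
\frac{f_\theta}s=\frac{\sqrt U}2-\frac A{\sqrt U},\qquad
\frac f{1-c}=\sqrt U,\qquad
\frac f{1+c}=\sqrt{\frac h{y^2}+\frac By}.
\]
The first function increases with $y$, because $U+2A=B(1+y)>0$. The second increases and the third decreases. So $b_\pm$ are strictly increasing in $r$ and tend to $+\infty$. The coefficients $a_\pm$ are bounded above and tend to $\sqrt B$. Finally,
\[
u_+(0)=2p-2\sqrt h\ge0,\qquad u_-(0)=2\sqrt h\ge0,\qquad u_\pm(\infty)=0 .
\]

We drop the index and suppose that $u(r_0)\le0$ for some $r_0>0$. Let $v=u\exp(-\int_{r_0}^ra)$. If $b(r_0)\ge0$, then $v$ is strictly decreasing on $[r_0,\infty)$ by \eqref{eq:u}, and $u\to-\infty$. If $b(r_0)<0$, then $v$ is strictly increasing on $(0,r_0]$. Since $a$ is bounded above, this gives $u(0)<0$. Both conclusions are false.
\end{proof}

\subsection{The slope at the origin}

\begin{lemma}\label{lem:slope}
In cases (a) and (b) of Theorem \ref{thm:main}, every profile has $p\ge\sqrt h$.
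\end{lemma}

\begin{proof}
(a) By \eqref{eq:ode}, the function $Z=\xi^2-q^2+2kq-f^2$ satisfies
\[
Z'=-\frac2r(\xi-q)(\xi+q-k),\qquad Z(0)=4(\kappa p-h),\qquad Z(\infty)=0 .
\]
For large $r$ we have $q>k$. Suppose that $\xi+q-k$ has a last zero $r_0>0$. Then $Z'\le0$ beyond $r_0$, so $Z(r_0)\ge0$. But $Z(r_0)=k^2-f^2<0$, since $h\ge\kappa^2$ and $B>0$. Hence there is no such zero, and $Z(0)\ge0$. This gives $p\ge h/\kappa\ge\sqrt h$.

(b) After a dilation, $h=1$ and $\kappa^2\le1/0.79$. Suppose that $p<1$. We use the variable $t=1+c\in(0,2)$, for which $t'=s\xi$, $s^2=t(2-t)$ and $f^2=2(2-t)$. By \eqref{eq:H},
\[
\frac{\dd H}{\dd t}=4\kappa sr-2r^2\le2\kappa^2s^2,\qquad\text{so}\qquad H\le0.85\,t^2(3-t).
\]
Consequently
\[
r^2\xi^2=s^2+H\le t\,(2+1.55t-0.85t^2)\le2.71\,t .
\]
This also gives $(sr\xi)^2\le t^2P$ with $P=4+1.1t-3.25t^2+0.85t^3$. By convexity, $2P^{-1/2}\ge1-(P-4)/8$. Hence
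\[
\frac{\dd}{\dd t}\log\frac{r^2}{2t}=\frac2{sr\xi}-\frac1t\ge-\frac{1.1-3.25t+0.85t^2}8 .
\]
The primitive of the last numerator which vanishes at $0$ is at most $0.24$ on $[0,2]$. Moreover $r^2/(2t)\to p^{-2}>1$ as $t\to0$. Thus $r^2\ge2t\,\ee^{-0.03}\ge1.94\,t$, and we obtain
\[
\xi\le1.183,\qquad q^2\le f^2/3.88,\qquad f^2-q^2\ge w^2\quad\text{with }w=1.723\sin(\theta/2).
\]
It follows that
\[
M\ge w+\frac{(w-\xi)^2}{2\xi}\ge w+\frac{(w-1.183)_+^2}{2.366},\qquad
w-1.183\ge0.54\bigl(1-0.4(\pi-\theta)^2\bigr).
\]
Integrating \eqref{eq:poho} over $(0,\infty)$, we arrive at
\[
\pi\kappa=\int_0^\pi M\dd\theta\ge3.446+\frac{0.54^2}{2.366}\cdot\frac8{15}\sqrt{2.5}>3.549 .
\]
This contradicts $\pi\kappa\le\pi/\sqrt{0.79}<3.535$.
\end{proof}

\section{Global rigidity and the two thresholds}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The integral $\int_0^\pi f\dd\theta$ exceeds $\pi\sqrt h$ in case (a), equals $4\sqrt h$ in case (b), and equals $2\sqrt{2A}$ in case (c). In each case it exceeds $\pi\kappa$, so Lemma \ref{lem:exist} provides a profile. We have $p\ge\sqrt h$ by Lemma \ref{lem:slope} in cases (a) and (b), and trivially in case (c). Lemma \ref{lem:triangle} and Proposition \ref{prop:cond} give the result.
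\end{proof}

For test functions $\theta$ with rapid decay, an integration by parts gives
\begin{equation}\label{eq:radial}
\frac{\E(m_\theta)}{2\pi}=\int_0^\infty\Bigl(\frac{\xi^2+q^2+f^2}2-2\kappa s^2\xi\Bigr)r\dd r .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
(i) Here $f=\sqrt B\,s$, and the condition on $A$ reads $2\sqrt B>\pi\kappa$. It is sufficient by Theorem \ref{thm:main}. For necessity, take $\theta(r)=2\arctan\ee^{-\sqrt B(r-R)}$ for $r\ge1$, continued linearly to $\theta(0)=\pi$. For $r\ge1$, the functions $s$ and $\xi=f$ are even in $r-R$. Hence \eqref{eq:radial} gives
\[
\E(m_\theta)=2\pi R\,(2\sqrt B-\pi\kappa)+O(1/R)\qquad\text{as }R\to\infty .
\]
If $2\sqrt B<\pi\kappa$, the infimum is $-\infty$. If $2\sqrt B=\pi\kappa$, it is at most $0$. In this last case \eqref{eq:weights} holds with
\[
\xi=f,\qquad q=0,\qquad\tau=\frac1{s^2}\int_0^\theta\Bigl(1-\frac4\pi\sin t\Bigr)\sin t\dd t .
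\]
The function $\tau$ is odd about $\pi/2$, and $|\tau|<(1-c)/s^2\le1$ on $(0,\pi/2]$. Proposition \ref{prop:identity} shows that $\E(m)\ge0$. Equality forces $Y=0$ and hence $Q(m)=0$. So the infimum in degree $-1$ is not attained.

(ii) Let $I(h)$ be the least energy in degree $-1$, for $h\ge0.79\kappa^2$. It is an attained infimum of strictly increasing affine functions of $h$. Thus it is strictly increasing and concave, and hence continuous for $h>0.79\kappa^2$. By \eqref{eq:XY} the energy density is at least $h(1-c)-k^2$, so $I(h)>0$ for $h>2\kappa^2$.

Next let $1-\cos\theta=2\ee^{-r^2/\lambda^2}$. Then \eqref{eq:radial} equals $J_0-\kappa\lambda J_1+h\lambda^2$, where
\[
J_0=\frac{\pi^2}6+\log2<2.3381,\qquad J_1=8\int_0^\infty\ee^{-3u/2}\sqrt{u(1-\ee^{-u})}\dd u .
\]
Using $\sinh z\ge z(1+z^2/12)^2$ with $z=u/2$, we find
\[
J_1\ge8\int_0^\infty\ee^{-7u/4}\Bigl(u+\frac{u^3}{48}\Bigr)\dd u=\frac{6528}{2401}>2.7188 .
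\]
Hence $J_1^2/(4J_0)>0.7903$, and optimising in $\lambda$ gives $I(0.7903\kappa^2)<0$. So $I$ has exactly one zero $h_c$.

At $h=h_c$, inequality \eqref{eq:main} reads $\E\ge0$ on $\M$. This persists for larger $h$, since $\E$ increases with $h$. For $h<h_c$, the skyrmion belonging to $h_c$ has negative energy.
\end{proof}

\begin{remark}
Under the assumptions of Theorem \ref{thm:main}, the infimum of $\E$ in degree $-d$ is $d\,\E(m_\theta)$ for every integer $d\ge1$, and it is not attained for $d\ge2$. The lower bound and non-attainment are part of the theorem. The upper bound follows by cutting off $\theta$ at a large radius and placing $d$ copies far apart.
\end{remark}

\section{On the baby Skyrme model}\label{sec:baby}

We now use $y=\cot^2(\theta/2)\in(0,\infty)$ as the level parameter and put $\rho=(1+y)^{-2}$, so that $V=2\rho U$. Let $\Phi(z)=z+1/z$ for $z\ge1$ and $\Phi(z)=2$ for $z\le1$. For $S\ge0$ and $a>0$ define
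\[
L_0(y,a)=\frac{4\rho^2}a+\rho Ua,\qquad L(y,S,a)=\rho\,\Phi\Bigl(\frac S{ya}\Bigr)+L_0(y,a).
\]
The function $L$ is non-decreasing in $S$. The function $L_0$ is strictly convex in $a$ and minimal at $a_*(y)=2\sqrt{\rho/U}$, which decreases to zero as $y\to\infty$.

\subsection{A lower bound on each level}
Let $m\in\M$ have degree $-1$ and $\F(m)<\infty$. Set $\Omega_y=\{\cot^2(\varphi/2)<y\}$ and $\pi S(y)=|\Omega_y|$. Let $a=S'$ be the derivative of this monotone function, which exists almost everywhere.

\begin{lemma}\label{lem:level}
We have $a>0$ almost everywhere and $\F(m)\ge2\pi\int_0^\infty L(y,S,a)\dd y$.
\end{lemma}

\begin{proof}
For almost every $y$ write
\[
\av u=\frac1{4\pi\rho}\frac{\dd}{\dd y}\int_{\Omega_y}u\dd x .
\]
By taking difference quotients, we see that these averages obey the Cauchy--Schwarz inequality. We have $\av1=a/(4\rho)$. Lemma \ref{lem:degree} gives $S>0$ and $\av{X\cdot Y}=1$. The coarea formula and the isoperimetric inequality give
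\begin{equation}\label{eq:iso}
\av{|X|}=\frac{\operatorname{Per}(\Omega_y)}{4\pi\sqrt{\rho y}}\ge\sqrt{\frac S{4\rho y}} .
\end{equation}
By Cauchy--Schwarz, $a>0$ and
\begin{equation}\label{eq:CS}
\Gamma:=\av{|X|^2}\ge\frac{\av{|X|}^2}{\av1}\ge\frac S{ya},\qquad
\av{|Y|^2}\ge\frac1\Gamma,\qquad
\av{\omega^2}\ge\frac{4\rho}a .
\end{equation}
The energy density is non-negative, so
\[
\F(m)\ge2\pi\int_0^\infty\rho\,\av{|X|^2+|Y|^2+\omega^2+2V}\dd y .
\]
It remains to note that $\Gamma+1/\Gamma\ge\Phi(\Gamma)\ge\Phi(S/(ya))$.
\end{proof}

\subsection{An axisymmetric competitor}
The bound of Lemma \ref{lem:level} is the energy of a hedgehog only if $a\le S/y$. We can arrange this at no cost.

\begin{lemma}\label{lem:rearr}
There is a function $\hat a$ with primitive $\hat S(y)=\int_0^y\hat a$ such that $0<\hat a\le\hat S/y$ almost everywhere and
\[
\int_0^\infty L(y,\hat S,\hat a)\dd y\le\int_0^\infty L(y,S,a)\dd y .
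\]
Equality implies $\hat a=a$ almost everywhere.
\end{lemma}

\begin{proof}
Starting from $a_0=a$, set $a_{j+1}=\min\{a,\max\{y^{-1}\int_0^ya_j,\,a_*\}\}$. This sequence is non-increasing. Its limit $\tilde a$ satisfies
\[
\tilde a=\min\{a,\max\{R,a_*\}\}>0,\qquad R=\tilde S/y,\qquad\tilde S=\int_0^y\tilde a\le S .
\]
Where $\tilde a=a$, we have $L(y,\tilde S,\tilde a)\le L(y,S,a)$ by monotonicity in $S$. Where $\tilde a<a$, we have $\tilde a\ge R$ and $\tilde a\ge a_*$. Then $\Phi(R/\tilde a)=2$ and $L_0(y,\tilde a)<L_0(y,a)$, so the same inequality is strict.

Since $yR'=\tilde a-R$, we have $R'\le0$ wherever $R\ge a_*$. As $a_*$ decreases, it follows that
\[
\hat R(y):=\sup_{z\ge y}R(z)\le\max\{R(y),a_*(y)\}.
\]
The function $\hat R$ is non-increasing and locally absolutely continuous. On each component $(y_1,y_2)$ of $\{\hat R>R\}$ it equals a constant $R_0$ with $R_0\le a_*$ there. In particular $y_2<\infty$, and $R_0y-\tilde S$ is positive inside the component and vanishes at both ends.

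Set $\hat S=y\hat R$ and $\hat a=\hat S'$. Then $\hat a\le\hat S/y$. We have $\hat S(0+)=0$, since $\hat S(y)\le\max\{\tilde S(\delta),y\hat R(\delta)\}$ for $y<\delta$. Outside the components, $(\hat S,\hat a)=(\tilde S,\tilde a)$ almost everywhere. On a component, $\hat a=R_0$ and the term $\Phi$ takes its least value $2$. There the function
\[
g=\partial_aL_0(y,R_0)=\rho\,(U-4\rho/R_0^2)
\]
is non-positive, and hence $g'>0$. By convexity and an integration by parts,
\[
\int_{y_1}^{y_2}L_0(y,\tilde a)-L_0(y,R_0)\dd y\ge\int_{y_1}^{y_2}g\,(\tilde a-R_0)\dd y=\int_{y_1}^{y_2}g'\,(R_0y-\tilde S)\dd y>0 .
\]
Summing over the components proves both claims.
\end{proof}

Define $\theta$ by $r^2=\hat S(\cot^2(\theta/2))$, and by $\theta=0$ for $r^2\ge\hat S(\infty)$. It is non-increasing, and locally absolutely continuous because $\hat a>0$. For $m^*:=m_\theta$ every step in Lemma \ref{lem:level} is an equality, since $\Gamma=\xi/q=\hat S/(y\hat a)\ge1$. Thus $m^*\in\M$, $Q(m^*)=-1$ and
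\begin{equation}\label{eq:star}
\F(m^*)=2\pi\int_0^\infty L(y,\hat S,\hat a)\dd y\le\F(m).
\end{equation}

\subsection{Existence, symmetry and uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:baby}]
By \eqref{eq:star} there is a minimising sequence $m_{\theta_j}$ with $\theta_j$ non-increasing and $\F(m_{\theta_j})\le C$. The quartic term and the inequality $\xi f\le(\xi^2+f^2)/2$ give
\[
2\pi\bigl(1+\cos\theta_j(r)\bigr)\le\sqrt{2\pi C}\,r,\qquad 2\pi r\int_0^{\theta_j(r)}f\dd\theta\le C .
\]
A subsequence converges locally uniformly and weakly in $H^1_{\rm loc}((0,\infty))$. By the two bounds, the limit has boundary values $\pi$ and $0$. The integrand is non-negative and convex in $\theta'$, so the limit gives a minimiser.

Now let $m$ be any minimiser. Then $m^*=m_\theta$ is one too, and $\hat a=a$. The function $\theta$ minimises
\[
\int_0^\infty\bigl((1+s^2/r^2)\,\theta'^2+s^2/r^2+2V(c)\bigr)r\dd r
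\]
under compactly supported perturbations. It therefore solves a regular analytic equation on $(0,\infty)$ and is analytic. In particular $\theta>0$ and $\xi\ge q>0$. If $\xi\equiv q$, then $\cot(\theta/2)$ is proportional to $r$ and $m_\theta-e_3\notin L^2$. Hence $\xi>q$ almost everywhere, and
\[
\Gamma\ge\frac S{ya}\ge\frac{\hat S}{y\hat a}=\frac\xi q>1 .
\]
As $\Phi$ is strictly increasing on $[1,\infty)$, we deduce that $S=\hat S$ and that \eqref{eq:iso} and \eqref{eq:CS} are equalities almost everywhere. So almost every $\Omega_y$ is a disc, and
\[
\av{(|X|-\xi)^2}=0,\qquad\av{|Y-qX/\xi|^2}=0 .
\]
Since $S$ is locally absolutely continuous, this gives $|X|=\xi$ and $Y=qX/\xi$ almost everywhere in $\Omega$.

Consider two of these discs, with radii $r_1<r_2$. The function $\min\{\max\{r(\varphi),r_1\},r_2\}$ is $1$-Lipschitz. It equals $r_1$ on the smaller disc and $r_2$ outside the larger one, so the discs are concentric. After a translation, $\varphi(x)=\theta(|x|)$. Then $Y=qx/|x|$, which means $\nabla\alpha=\nabla\vartheta$. Thus $m$ is a hedgehog.

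Finally let $h\ge2A$, so that $V$ is strictly decreasing in $y$. In terms of $\ell=\log S$, the energy of a hedgehog with $\theta'<0$ is
\[
2\pi\int_0^\infty\rho\Bigl(y\ell'+\frac1{y\ell'}\Bigr)+\frac{4\rho^2\ee^{-\ell}}{\ell'}\dd y+\pi\int_0^\infty\ee^{\ell}\,\Bigl|\frac{\dd V}{\dd y}\Bigr|\dd y .
\]
This functional is strictly convex in $\ell$, so all minimisers have the same $\theta$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not cover the whole phase diagram of $\E$. We leave open the case $A\ne0$, $0<h<\kappa^2$, and the case $A=0$, $\pi^2/16<h/\kappa^2<0.79$. By Lemma \ref{lem:triangle} and Proposition \ref{prop:cond}, its conclusion holds there whenever some profile satisfies $|\theta'(0)|\ge\sqrt h$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BRS} B. Barton-Singer, C. Ross, B. J. Schroers, \emph{Magnetic skyrmions at critical coupling}, Comm. Math. Phys. 375 (2020).
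\bibitem{BMS} A. Bernand-Mantel, C. B. Muratov, T. M. Simon, \emph{A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $\Sp$}, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{BH} A. Bogdanov, A. Hubert, \emph{Thermodynamically stable magnetic vortex states in magnetic crystals}, J. Magn. Magn. Mater. 138 (1994).
\bibitem{BY} A. N. Bogdanov, D. A. Yablonskii, \emph{Thermodynamically stable ``vortices'' in magnetically ordered crystals. The mixed state of magnets}, Sov. Phys. JETP 68 (1989).
\bibitem{BZ} J. E. Brothers, W. P. Ziemer, \emph{Minimal rearrangements of Sobolev functions}, J. Reine Angew. Math. 384 (1988).
\bibitem{DM} L. D\"oring, C. Melcher, \emph{Compactness results for static and dynamic chiral skyrmions near the conformal limit}, Calc. Var. Partial Differential Equations 56 (2017).
\bibitem{GW} S. Gustafson, L. Wang, \emph{Co-rotational chiral magnetic skyrmions near harmonic maps}, J. Funct. Anal. 280 (2021).
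\bibitem{IS} S. Ibrahim, I. Shimizu, \emph{Phase transition threshold and stability of magnetic skyrmions}, Comm. Math. Phys. 402 (2023).
\bibitem{KMV} S. Komineas, C. Melcher, S. Venakides, \emph{The profile of chiral skyrmions of small radius}, Nonlinearity 33 (2020).
\bibitem{LZ} J. Li, X. Zhu, \emph{Existence of 2D skyrmions}, Math. Z. 268 (2011).
\bibitem{LM} X. Li, C. Melcher, \emph{Stability of axisymmetric chiral skyrmions}, J. Funct. Anal. 275 (2018).
\bibitem{LY} F. Lin, Y. Yang, \emph{Existence of two-dimensional skyrmions via the concentration-compactness method}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Mel} C. Melcher, \emph{Chiral skyrmions in the plane}, Proc. R. Soc. A 470 (2014).
\bibitem{Nie} L. Niebel, \emph{Global rigidity of two-dimensional bubbles}, arXiv preprint (2025).
\bibitem{PSZ} B. M. A. G. Piette, B. J. Schroers, W. J. Zakrzewski, \emph{Multisolitons in a two-dimensional Skyrme model}, Z. Phys. C 65 (1995).
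\bibitem{SU} R. Schoen, K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).
\bibitem{Siv} J. Sivaloganathan, \emph{The generalised Hamilton--Jacobi inequality and the stability of equilibria in nonlinear elasticity}, Arch. Ration. Mech. Anal. 107 (1989).
\bibitem{Tal} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976).
\bibitem{Wei} T. Weidig, \emph{The baby Skyrme models and their multi-skyrmions}, Nonlinearity 12 (1999).
\end{thebibliography}

\end{document}
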